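\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Well-posedness of the Hasselmann equation]
{Stability and uniqueness for the Hasselmann kinetic equation of gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hasselmann equation, which governs the spectrum of gravity waves on deep water, is locally well posed. The exact collision kernel is used, with no cutoff and no isotropy assumption. The core of the proof is a stability estimate in a weighted Hellinger distance, in which the scattering of short waves by long waves is treated like the grazing collisions of a gas. We obtain existence and uniqueness for rough spectra whose decay at infinity is critical for the scaling of the equation, and a lifespan which depends only on a scale-invariant norm. For data with finite Fisher information, the spectrum may also be as singular at the origin as the two Kolmogorov--Zakharov spectra.
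\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Hasselmann equation}

A random field of weakly nonlinear gravity waves on deep water is described by its action spectrum $n(t,k)\ge0$, $k\in\R^2$. Hasselmann \cite{Has} derived for it the equation
\begin{equation}\label{eq}
\partial_t n=Q(n),
\end{equation}
on which spectral wave forecasting is based \cite{Kom}. In suitable units,
\begin{multline*}
Q(n)(k_1)=\int_{\R^6} B\,\big[n_3n_4(n_1+n_2)-n_1n_2(n_3+n_4)\big]\\
\times\delta(k_1+k_2-k_3-k_4)\,\delta(\Omega)\,dk_2\,dk_3\,dk_4,
\end{multline*}
where $n_i=n(k_i)$, $\omega_i=\omega(k_i)=|k_i|^{1/2}$ and $\Omega=\omega_1+\omega_2-\omega_3-\omega_4$. Quartets in the support of the two Dirac masses are called resonant.

We use Webb's expression of the kernel \cite{Webb}, in the corrected form found for instance in \cite{vV}. Put $\kappa_i=|k_i|$, $x_{ij}=k_i\cdot k_j$, $s_+=\omega_1+\omega_2$, $d=\omega_1-\omega_3$ and $s_-=\omega_1-\omega_4$. Then $B=\Gamma^2/(\omega_1\omega_2\omega_3\omega_4)$, where $\Gamma=\Gamma_1+\dots+\Gamma_6$ and
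\begin{align*}
\Gamma_1&=\frac{2s_+^2(\kappa_1\kappa_2-x_{12})(\kappa_3\kappa_4-x_{34})}{|k_1+k_2|-s_+^2},\\
\Gamma_2&=\frac{2d^2(\kappa_1\kappa_3+x_{13})(\kappa_2\kappa_4+x_{24})}{|k_1-k_3|-d^2},\\
\Gamma_3&=\frac{2s_-^2(\kappa_1\kappa_4+x_{14})(\kappa_2\kappa_3+x_{23})}{|k_1-k_4|-s_-^2},\\
\Gamma_4&=\tfrac12(x_{12}x_{34}+x_{13}x_{24}+x_{14}x_{23})+\tfrac52\kappa_1\kappa_2\kappa_3\kappa_4,\\
\Gamma_5&=\tfrac14\big[-(x_{12}+x_{34})s_+^4+(x_{13}+x_{24})d^4+(x_{14}+x_{23})s_-^4\big],\\
\Gamma_6&=s_+^2\,d^2\,s_-^2\,(\kappa_1+\kappa_2+\kappa_3+\kappa_4).
\end{align*}
On resonant quartets, $B$ is unchanged by $1\leftrightarrow2$, by $3\leftrightarrow4$ and by $(1,2)\leftrightarrow(3,4)$. The formal conservation of action, energy and momentum, that is of $\int n\,\varphi\,dk$ for $\varphi=1,\omega,k$, follows. The kernel is also rotation invariant and homogeneous of degree $6$. Identifying $\R^2$ with $\mathbb C$, we see that if $n$ is a solution, then so is
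\begin{equation}\label{sym}
n^z(t,k)=|z|^{19/4}\,n(t,zk),\qquad z\in\mathbb C\setminus\{0\}.
\end{equation}
The critical rate of decay is therefore $|k|^{-19/4}$.

\subsection{Assumptions on the spectrum}

Fix $p\in[20,+\infty)$. For $N\in2^{\mathbb Z}$, let $\cC_N=\{N/8\le|k|\le4N\}$ and
\[
\|U\|_{r,N}=\Big(N^{-2}\int_{\cC_N}|U|^r\,dk\Big)^{1/r},\qquad a_N(n)=N^{19/4}\|n\|_{p,N}.
\]
For $\theta\ge0$ we set
\[
\|n\|_\theta^2=\sum_N\max(1,N^{-2\theta})\,a_N(n)^2 .
\]
Up to equivalence, the norm $\|\cdot\|_0$ is invariant under \eqref{sym}. The index $\theta$ only restricts the behavior near $k=0$. We also need a weight and a Fisher information:
\[
w(k)=\Big(\frac{|k|}{1+|k|}\Big)^{11/4},\qquad \cI(n)=\int_{\R^2}w\,|k|^2\,|\nabla\sqrt n|^2\,dk .
\]
We work with nonnegative spectra under one of two assumptions.
\begin{itemize}
\item[{\bf H1.}] (Rough spectra.) $\|n\|_{9/4}<+\infty$.
\item[{\bf H2.}] (Singular spectra.) $\|n\|_{1/2}<+\infty$ and $\cI(n)<+\infty$.
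\end{itemize}

Suppose for example that $n\le C|k|^{-\alpha}$ for $|k|\le1$ and $n\le C|k|^{-m}$ for $|k|\ge1$, with $m>19/4$. Then {\bf H1} holds if $\alpha<5/2$, and the first condition of {\bf H2} holds if $\alpha<17/4$. In particular, {\bf H2} allows $n$ to coincide near the origin with either of the Kolmogorov--Zakharov spectra $|k|^{-4}$ and $|k|^{-23/6}$ (see \cite{ZLF}).

\subsection{Goals, existing results and difficulties}

Most of the rigorous theory of four-wave kinetic equations concerns the cubic Schr\"odinger equation, for which the kernel is constant. We refer to \cite{EV} for isotropic solutions, to \cite{GIT} for local well-posedness in almost critical spaces, and to \cite{EM,Wang} for recent results near stationary spectra. Unbounded kernels are more delicate. A one-dimensional model is solved locally in \cite{GLZ}. For quasilinear Schr\"odinger models, it is shown in \cite{AL} that the problem becomes ill posed in weighted $L^\infty$ spaces when the kernel grows too fast; see also \cite{LL} for isotropic measure solutions.

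For equation \eqref{eq} itself, the closest work is that of Pan and Wu \cite{PW}. They bound $B$ rigorously for quartets made of two long and two short waves, and they construct local solutions for data in weighted $L^2\cap L^\infty$ spaces. We are not aware of a uniqueness theorem for \eqref{eq} in any class, nor of an existence theorem at the critical decay or with Kolmogorov--Zakharov singularities. This paper provides all three.

The difficulty comes from the quartets just mentioned. When a wave with $|k|\sim K$ is scattered by waves with $|l|\sim L\ll K$, its wave vector jumps by $O(L)$, at a rate which can be of order $(K/L)^2a_L^2$. This is unbounded as $K\to\infty$. For $n\sim|k|^{-\alpha}$ near the origin, the sum over $L$ even diverges as soon as $\alpha\ge15/4$. These interactions thus resemble the grazing collisions of the Boltzmann equation without angular cutoff, with a singularity of order $\nu=2\alpha-15/2$.

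We adapt the method which Desvillettes and Mouhot \cite{DM} introduced for that equation. They estimate the difference $D=f-g$ of two solutions without differentiating it. When the singular operator acts on $D$, it has a favorable sign. In the remaining term, a discrete integration by parts moves the finite difference onto the sum $S=f+g$, where it is paid for by regularity. That regularity is then propagated by an estimate of the same kind.

Their functional, a weighted integral of $|D|$, is not well suited to \eqref{eq}. The short waves act back on the long ones through the increments of $D$, with a factor $K^2$, and an $L^1$ estimate produces no dissipation which could absorb this term. We use $D^2/S$ instead. An increment of $D$ splits into an increment of $D/S$, which is dissipated, and an increment of $S$. The latter is controlled by the dissipation of $f$ and $g$ themselves and, under {\bf H2}, by the Fisher information. The symmetries \eqref{sym} take the place of translation invariance.

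Some other ingredients are borrowed. The bound on $B$ in Lemma~\ref{kernel} is known \cite{GZ,KNPS,PW}; we include a short proof for completeness. Weights are inserted in symmetric jump operators by Davies' method \cite{CKS}, and we use frequency envelopes as in \cite{Tao}. The description of the Fisher information as an infinitesimal Hellinger distance is classical.

\subsection{Notation}

The letters $K,L,N$ denote powers of $2$, and $w_N$ is the value of $w$ at $|k|=N$. Constants $c,C>0$ depend only on $p$ unless stated otherwise. For $f,g\ge0$ we put
\[
\cH(f,g)=\int_{\R^2}w\,\frac{(f-g)^2}{f+g}\,dk,
\]
with $0/0=0$. Writing $L^1_w=L^1(w\,dk)$, we have
\begin{gather}
(\sqrt f-\sqrt g)^2\le\frac{(f-g)^2}{f+g}\le2(\sqrt f-\sqrt g)^2,\label{hell}\\
\cH(f,g)\le\|f-g\|_{L^1_w}\le\cH(f,g)^{1/2}\,\|f+g\|_{L^1_w}^{1/2}.\label{hell2}
\end{gather}
Note also that $\|n\|_{L^1_w}\le C\sum_N(1+N)^{-11/4}a_N(n)\le C\|n\|_{1/2}$.

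A {\em solution of class} {\bf H1} (resp.\ {\bf H2}) on $[0,T]$ is a measurable function $n\ge0$ such that the quantities in {\bf H1} (resp.\ {\bf H2}) are bounded on $[0,T]$ and
\[
n(t)=n(0)+\int_0^tQ(n(s))\,ds\quad\text{in }L^1_w .
\]
By Lemma~\ref{conv} below, the collision integral converges absolutely in $L^1_w$ for such functions.

\subsection{Statement of the results}

We begin with the stability estimate.

\begin{theorem}\label{stab}
Let $f$ and $g$ be two solutions of \eqref{eq} on $[0,T]$.

If both are of class {\bf H1}, then for $t\in[0,T]$,
\[
\cH(f(t),g(t))\le C_s\,\cH(f(0),g(0)),
\]
where $C_s$ depends only on $p$, $T$ and $\sup_t\|f(t)+g(t)\|_{9/4}$.

If both are of class {\bf H2}, then for $t\in[0,T]$,
\[
\cH(f(t),g(t))\le\cH(f(0),g(0))\,\exp\Big(C_s+C_s\int_0^t\big(\cI(f)+\cI(g)\big)^{4/5}ds\Big),
\]
where $C_s$ depends only on $p$, $T$ and $\sup_t\|f(t)+g(t)\|_{1/2}$.
\end{theorem}

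Together with the propagation of the relevant norms, this solves the local Cauchy problem.

\begin{theorem}\label{cauchy}
Let $n_0\ge0$.
\begin{itemize}
\item If $n_0$ satisfies {\bf H1}, equation \eqref{eq} has a unique maximal solution with datum $n_0$ which is of class {\bf H1} on the compact subintervals of its interval of existence $[0,T^*)$. Moreover
\begin{equation}\label{life}
T^*-t\ge c\,\|n(t)\|_0^{-2}\qquad\text{for all }t\in[0,T^*).
\end{equation}
If $\cI(n_0)<+\infty$, then $\cI(n(t))$ is locally bounded on $[0,T^*)$. If $\|n_0\|_\theta<+\infty$ for some $\theta>11/4$, then action, energy and momentum are finite and conserved.
\item If $n_0$ satisfies {\bf H2}, there is $T>0$, depending only on $p$, $\|n_0\|_{1/2}$ and $\cI(n_0)$, such that \eqref{eq} has a unique solution of class {\bf H2} on $[0,T]$ with datum $n_0$.
\end{itemize}
\end{theorem}

\begin{remark}
The first statement applies to every measurable datum such that $0\le n_0\le C(1+|k|)^{-m}$ with $m>19/4$. No smoothness and no lower bound are required. By \eqref{life}, such a solution can only cease to exist through the blow-up of the scale-invariant norm, at least at the rate $(T^*-t)^{-1/2}$. Any faster algebraic decay of the sequence $a_N(n_0)$ persists until then, by Proposition~\ref{size}.
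\end{remark}

\subsection{Plan of the paper}

Section~\ref{s2} collects the estimates on the kernel and on the resonant set. Theorem~\ref{stab} is proved in Section~\ref{s3}, up to two {\it a priori} bounds on a single solution. These bounds are established in Section~\ref{s4}, where we then prove Theorem~\ref{cauchy}, first for rough spectra and then for singular ones.

\section{Estimates on the collision operator}\label{s2}

\subsection{Size of the kernel}

Every resonant quartet consists of two short waves of comparable length and two long waves of comparable length.

\begin{lemma}\label{kernel}
Consider a resonant quartet of nonzero vectors with $\kappa_1\ge\kappa_2$ and $\kappa_3\ge\kappa_4$. Then $\min(\kappa_1,\kappa_3)\ge\max(\kappa_2,\kappa_4)$, the ratios $\kappa_1/\kappa_3$ and $\kappa_2/\kappa_4$ lie in $[1/4,4]$, and, wherever $B$ is defined,
\[
B\le C\,\kappa_1^2\,\kappa_2^4 .
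\]
\end{lemma}

\begin{proof}
By symmetry we may assume that $d=\omega_1-\omega_3=\omega_4-\omega_2\ge0$. Then $\omega_1\ge\omega_3\ge\omega_4\ge\omega_2$. With $q=k_1-k_3=k_4-k_2$,
\[
(\omega_4-\omega_2)(3\omega_4-\omega_2)\le d\,(\omega_1+\omega_3)=\kappa_1-\kappa_3\le|q|\le\omega_2^2+\omega_4^2 .
\]
This gives $\omega_4\le2\omega_2$, and then $\omega_1=\omega_3+d\le\frac32\omega_3$.

By homogeneity we now take $\kappa_4=1$. Let $W=(\omega_1+\omega_3)/2$. We have to prove that $\Gamma=O(W^3)$. For bounded $W$ this follows from the inequalities $s_+^2-|k_1+k_2|\ge2\omega_1\omega_2$ and $|k_1-k_j|-(\omega_1-\omega_j)^2\ge2\omega_j(\omega_1-\omega_j)$, $j=3,4$.

For large $W$, set
\[
\bar k=\frac{k_1+k_3}2,\quad \bar l=\frac{k_2+k_4}2,\quad b=\frac{\omega_2+\omega_4}2,\quad
\xi=\frac{\bar k\cdot\bar l}{|\bar k|},\quad \eta=\frac{\bar k\cdot q}{|\bar k|}.
\]
Then $s_\pm=W\pm b$ and $d=\eta/(2W)+O(W^{-3})$. Up to errors $O(W^{-2})$,
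\begin{gather*}
|\bar k|=W^2,\qquad |k_1+k_2|=W^2+\xi,\qquad |k_1-k_4|=W^2-\xi,\\
\kappa_2=b^2-bd,\qquad \kappa_4=b^2+bd .
\end{gather*}
It follows that
\begin{align*}
\Gamma_1&=W^4\Big[-\frac Wb-\frac{3b^2+\xi}{2b^2}\Big]\Big[(b^2-\xi)^2-\frac{\eta^2}4+\frac{b\eta^2}{2W}\Big]+O(W^3),\\
\Gamma_3&=W^4\Big[\frac Wb-\frac{3b^2-\xi}{2b^2}\Big]\Big[(b^2+\xi)^2-\frac{\eta^2}4-\frac{b\eta^2}{2W}\Big]+O(W^3).
\end{align*}
Since $|d|\le|q|/(2W)$, we have $\Gamma_2=O(W^2)$. Next, $x_{12}+x_{34}=2\bar k\cdot\bar l-|q|^2/2$, $x_{14}+x_{23}=2\bar k\cdot\bar l+|q|^2/2$ and $x_{24}=|\bar l|^2-|q|^2/4$. Hence, up to errors $O(W^3)$,
\begin{align*}
\Gamma_1+\Gamma_3&=4b\xi W^5-\big(3b^4+\xi^2+\tfrac14\eta^2\big)W^4,\\
\Gamma_4&=\big(\xi^2-\tfrac14\eta^2+\tfrac12|\bar l|^2-\tfrac18|q|^2+\tfrac52b^4\big)W^4,\\
\Gamma_5&=-4b\xi W^5+\tfrac14|q|^2W^4,\\
\Gamma_6&=\tfrac12\eta^2W^4 .
\end{align*}
The right-hand sides add up to $\frac12\big(|\bar l|^2+\frac14|q|^2-b^4\big)W^4$. This is $O(W^2)$, because $|\bar l|^2+\frac14|q|^2=\frac12(\kappa_2^2+\kappa_4^2)=b^4+O(W^{-2})$.
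\end{proof}

\subsection{Dyadic decomposition}

From now on we write $(k,l,k',l')$ for $(k_1,k_2,k_3,k_4)$. Let $\mu$ be twice the restriction of the measure
\[
B\,\delta(k+l-k'-l')\,\delta(\Omega)\,dk\,dl\,dk'\,dl'
\]
to the set $\{|k|>|l|,\ |k'|>|l'|\}$. The cases of equality are negligible. Subscripts denote evaluation, and $\Delta n=n_{k'}-n_k$. The symmetries of $B$ give
\begin{equation}\label{weak}
\int Q(n)\,\varphi\,dk=\int J(n)\,(\varphi_k+\varphi_l)\,d\mu,
\end{equation}
where
\[
J(n)=n_ln_{l'}\,\Delta n+n_kn_{k'}\,(n_{l'}-n_l).
\]

For $K\ge L$, let $\mu_{KL}$ be the restriction of $\mu$ to the {\em block}
\[
K\le\max(|k|,|k'|)<2K,\qquad L\le\max(|l|,|l'|)<2L .
\]
Let $Q_{KL}$ be the corresponding part of $Q$, and put $\lambda=K/L$. By Lemma~\ref{kernel}, the blocks cover the support of $\mu$, and on a block we have $k,k'\in\cC_K$, $l,l'\in\cC_L$, $|k'-k|\le4L$ and $B\le CK^2L^4$.

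The {\em exchange} $(k,l)\leftrightarrow(k',l')$ preserves $\mu_{KL}$. For every function $A$ invariant under it, we thus have the discrete integration by parts
\begin{equation}\label{ibp}
\int A\,\varphi_k\,\Delta\psi\,d\mu_{KL}=\int A\,\psi_k\,\Delta\varphi\,d\mu_{KL}=-\frac12\int A\,\Delta\varphi\,\Delta\psi\,d\mu_{KL}.
\end{equation}

We write $\langle F\rangle=K^{-4}L^{-15/2}\int F\,d\mu_{KL}$ and $k_s=(1-s)k+sk'$. If $x$ is one of the variables $k,k',l,l',k_s$, then $\|U_x\|_r$ stands for $\|U\|_{r,K}$ or $\|U\|_{r,L}$, according to the size of $x$.

\begin{lemma}\label{block}
There is $\lambda_0\ge64$ such that the following holds for all $U,V\ge0$.
\begin{itemize}
\item[(i)] If $\lambda\ge\lambda_0$, $s\in[0,1]$ and $y\in\{l,l'\}$, then $\langle U_{k_s}V_y\rangle\le C\|U\|_{1,K}\|V\|_{1,L}$.
\item[(ii)] If $x,y$ are two distinct variables among $k,k',l,l'$, and $r>2$, then
\[
\langle U_xV_y\rangle\le C_r\,\lambda^{2\iota/r}\,\|U_x\|_1\|V_y\|_r .
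\]
Here $\iota=1$ if $\{x,y\}$ is $\{k,k'\}$ or $\{l,l'\}$, and $\iota=0$ otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
We eliminate the momentum constraint, fix two variables, and compute the integral of $\delta(\Omega)$ in the last one by the coarea formula. The curves $\{\Omega=0\}$ which arise are semialgebraic of bounded complexity. By Crofton's formula, their length in any disc of radius $\rho$ is at most $C\rho$. We also use
\begin{equation}\label{grad}
|\nabla\omega(x)-\nabla\omega(y)|\ge c\,N^{-3/2}|x-y|\qquad\text{for }x,y\in\cC_N,
\end{equation}
which is immediate in polar coordinates.

For (i), fix $k_s$ and $y$. The gradient of $\Omega$ in the other long wave has length at least $cL^{-1/2}-CK^{-1/2}\ge cL^{-1/2}$, if $\lambda_0$ is large. The integral of $\delta(\Omega)$ is thus at most $CL^{3/2}$, which proves (i). For $\lambda\ge\lambda_0$, this also proves (ii) when $\iota=0$.

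If $k$ and $k'$ are fixed, \eqref{grad} bounds the integral of $\delta(\Omega)$ by $CL^{5/2}/|k-k'|$. H\"older's inequality on the disc $|k'-k|\le4L$ gives (ii) for this pair. If $l$ and $l'$ are fixed, the bound is $CK^{5/2}/|l-l'|$. This gives (ii) for the pair $\{l,l'\}$ with the factor $\lambda^{1/2}$, which suffices if $r\le4$. For $r>4$ we use $\langle UV\rangle\le\langle UV^{r/4}\rangle^{4/r}\langle U\rangle^{1-4/r}$ and $\langle U_x\rangle\le C\|U_x\|_1$.

It remains to treat $\lambda<\lambda_0$, and by scaling we take $L=1$. If exactly one of $x,y$ is primed, the integral of $\delta(\Omega)$ is at most $C/|x-y|$, and we conclude as before. Otherwise, by exchange, $\{x,y\}=\{k,l\}$, and
\[
\langle U_xV_y\rangle^2\le\big\langle U_xV_y^2\,|k'-l'|^{1/2}\big\rangle\,\big\langle U_x\,|k'-l'|^{-1/2}\big\rangle .
\]
In the first factor we fix $k$ and $l$. By \eqref{grad}, we are left with the integral of $|2k'-k-l|^{-1/2}$ along a curve, which is bounded. In the second factor we fix $x$ and $k'$. We are left with $C|x-k'|^{-1}$ times the integral of $|k'-l'|^{-1/2}$ along a curve described by $l'$, which is again bounded. Hence $\langle U_xV_y\rangle\le C\|U_x\|_1\|V_y\|_2$.
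\end{proof}

The Cauchy--Schwarz inequality and (ii) with $r=p/2$ now yield the four collision rates which are used throughout. If $S,U\ge0$ and $a_N=a_N(S)$, then, since $2/p\le1/10$,
\begin{align}
\int U_k\,S_lS_{l'}\,d\mu_{KL}&\le C\lambda^{2}\,a_L^2\int_{\cC_K}U,\label{R1}\\
\int U_k\,S_{k'}S_{l}\,d\mu_{KL}&\le C\lambda^{-2}\,a_Ka_L\int_{\cC_K}U,\label{R2}\\
\int U_l\,S_{l'}S_{k}\,d\mu_{KL}&\le C\lambda^{-13/20}\,a_Ka_L\int_{\cC_L}U,\label{R3}\\
\int U_l\,S_{k}S_{k'}\,d\mu_{KL}&\le C\lambda^{-11/2}\,a_K^2\int_{\cC_L}U.\label{R4}
\end{align}
In these bounds one may swap $k$ with $k'$ and, independently, $l$ with $l'$. The two factors $S$ may also be different functions. When $\lambda\ge\lambda_0$, the variable $k$ in \eqref{R1} may be replaced by $k_s$, by (i). Only the rate \eqref{R1} grows with $\lambda$.

\begin{lemma}\label{conv}
Under {\bf H1} or {\bf H2}, $\int w_k|J(n)|\,d\mu<+\infty$.
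\end{lemma}

\begin{proof}
Let $a_N=a_N(n)$ and $m_K=(1+K)^{-11/4}a_K$, so that $w_K\int_{\cC_K}n\le Cm_K$. By \eqref{R1} and \eqref{R2},
\begin{equation}\label{tail1}
\int w_k|J(n)|\,d\mu_{KL}\le C\big(\lambda^{-2}a_Ka_L+L^{-2}a_L^2\,K^2\big)\,m_K .
\end{equation}
This is summable under {\bf H1}. Under {\bf H2}, it is summable over $\lambda<\lambda_0$. For $\lambda\ge\lambda_0$ we use $|\Delta n|\le4L\int_0^1|\nabla n|(k_s)\,ds$ and $w_K\int_{\cC_K}|k||\nabla n|\le C(m_K\cI(n))^{1/2}$. We obtain
\begin{equation}\label{tail2}
\int w_k|J(n)|\,d\mu_{KL}\le C\lambda^{-2}a_Ka_L\,m_K+CL^{-1}a_L^2\,K\,\big(m_K\,\cI(n)\big)^{1/2},
\end{equation}
which is summable as well.
\end{proof}

Since $w_l\le w_k$, the series $\sum Q_{KL}(n)$ converges absolutely in $L^1_w$, and \eqref{weak} holds whenever $|\varphi|\le Cw$. In particular, solutions are Lipschitz in time with values in $L^1_w$.

All the estimates below are proved block by block. They hold with the same constants for the {\em truncated} equations, in which $Q$ is replaced by $Q^j=\sum_{2^{-j}\le L\le K\le2^j}Q_{KL}$, provided the sums are restricted to the retained blocks.

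\section{Proof of the stability estimates}\label{s3}

For a solution $n$ we introduce
\begin{equation}\label{defD}
\sigma(n)=\frac{|\Delta n|}{\sqrt{n_k+n_{k'}}},\qquad
\cD_{KL}(n)=K^{13/3}\int n_ln_{l'}\,\sigma(n)^{8/3}\,d\mu_{KL}.
\end{equation}
Proposition~\ref{size}, whose proof does not depend on this section, shows that
\begin{equation}\label{apriori}
\sum_N\sup_{t\le T}a_N(n(t))^2\le C_s,\qquad \sup_{K\ge L}\int_0^T\cD_{KL}(n)\,dt\le C_s,
\end{equation}
where $C_s$ depends only on $p$, $T$ and $\sup_t\|n(t)\|_0$.

\medskip\noindent{\bf Proof of Theorem~\ref{stab}.}
We set
\[
D=f-g,\quad S=f+g,\quad u=D/S\in[-1,1],\quad h=Su^2,\quad \sigma=\sigma(f)+\sigma(g),
\]
with $u=0$ where $S=0$. We also write $\cH=\cH(f,g)=\int wh$, $a_N=a_N(S)$ and $E_N=w_N\int_{\cC_N}h$. Thus $\sum_NE_N\le C\cH$. We shall often use $w_L\le w_K\le\lambda^{11/4}w_L$.

The function $h$ is a Lipschitz function of $(f,g)$, and $\partial_th=2u\,\partial_tD-u^2\,\partial_tS$ almost everywhere. By \eqref{weak},
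\begin{equation}\label{dH}
\frac{d\cH}{dt}=\sum_{K\ge L}\ \sum_{o\in\{k,l\}}\int w_o\Big[2u_o\big(J(f)-J(g)\big)-u_o^2\big(J(f)+J(g)\big)\Big]d\mu_{KL}.
\end{equation}
We split the contribution of a block as $I_1+I_2+I_3$. When $\lambda\ge\lambda_0$, we call $I_2$ and $I_3$ the contributions of the term $n_ln_{l'}\Delta n$ of $J$, for $o=k$ and $o=l$ respectively. Everything else is put in $I_1$. In Subsections~\ref{ss1}--\ref{ss3}, all integrals are taken with respect to $\mu_{KL}$.

\subsection{The interactions with bounded rate}\label{ss1}

Each term of $J(n)$ has the form $\pm M_n$, with $M_n=n_xn_yn_z$ and $x,y,z$ distinct. The negative terms contain both $n_k$ and $n_l$. By \eqref{hell},
\begin{align*}
\frac{(M_f-M_g)^2}{M_f+M_g}&\le2\big(\sqrt{M_f}-\sqrt{M_g}\big)^2\\
&\le6\,\big(h_xS_yS_z+S_xh_yS_z+S_xS_yh_z\big).
\end{align*}
For a positive term, the bracket in \eqref{dH} is at most the left-hand side, whatever the value of $u_o$. For a negative term, it is at most the left-hand side plus $2u_o^2S_xS_yS_z$. This has the same form as the right-hand side, since $o\in\{x,y,z\}$. We apply \eqref{R2} and \eqref{R4}, together with \eqref{R1} and \eqref{R3} when $\lambda<\lambda_0$, and find
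\begin{equation}\label{I1}
I_1\le C\|S\|_0^2\,\lambda^{-2}\,(E_K+E_L).
\end{equation}

\subsection{Scattering of the short waves}\label{ss2}

Put $A_f=f_lf_{l'}$, $A_g=g_lg_{l'}$, $A=(A_f+A_g)/2$ and $\tilde A=(A_f-A_g)/2$. These functions are invariant under the exchange, and
\begin{equation}\label{AA}
\tilde A^2/A\le\big(\sqrt{A_f}-\sqrt{A_g}\big)^2\le2\,(h_lS_{l'}+S_lh_{l'}).
\end{equation}
We have $I_2=I_{2,1}+I_{2,2}$, with
\begin{align*}
I_{2,1}&=\int A\,w_k\,\big(2u_k\,\Delta D-u_k^2\,\Delta S\big),\\
I_{2,2}&=\int\tilde A\,w_k\,\big(2u_k\,\Delta S-u_k^2\,\Delta D\big).
\end{align*}

In $I_{2,1}$ the jump operator acts on the difference. The identity
\[
2u_k\,\Delta D-u_k^2\,\Delta S=\Delta h-S_{k'}(\Delta u)^2,
\]
combined with \eqref{ibp} and the exchange, gives
\[
I_{2,1}\le\int A\,h_k\,|\Delta w|-c\,\cE,\qquad\text{where}\quad
\cE=w_K\int A\,(S_k+S_{k'})\,(\Delta u)^2 .
\]

In $I_{2,2}$ it is the coefficient which is perturbed. By \eqref{ibp},
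\[
I_{2,2}=-\frac12\int\tilde A\,\big[2\,\Delta(wu)\,\Delta S-\Delta(wu^2)\,\Delta D\big].
\]
Let $\underline u=\min(|u_k|,|u_{k'}|)$. Then $\underline u^2(S_k+S_{k'})\le h_k+h_{k'}$, and
\begin{gather*}
|\Delta(wu)|+|\Delta(wu^2)|\le C\,\big(w_K|\Delta u|+\underline u\,|\Delta w|\big),\\
|\Delta S|+|\Delta D|\le2\sigma\sqrt{S_k+S_{k'}} .
\end{gather*}
We use Young's inequality, \eqref{AA}, and $|\Delta w|\le Cw_K$. For any $\eps>0$,
\[
I_{2,2}\le\eps\,\cE+C\int A\,h_k\,|\Delta w|+C_\eps\,G_{KL},\qquad
G_{KL}:=w_K\int h_l\,S_{l'}\,\sigma^2 .
\]

Finally $|\Delta w|\le Cw_KL/(K(1+K))$, so that \eqref{R1} yields $\int Ah_k|\Delta w|\le CL^{-1}a_L^2E_K$. Choosing $\eps$ small, we obtain
\begin{equation}\label{I2}
I_2\le-c\,\cE+CL^{-1}a_L^2\,E_K+C\,G_{KL}.
\end{equation}

\subsection{Feedback on the long waves}\label{ss3}

This is the term which dictates the choice of $\cH$. It reads
\[
I_3=\int w_l\,\big[2u_l\,(A_f\Delta f-A_g\Delta g)-u_l^2\,(A_f\Delta f+A_g\Delta g)\big].
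\]
Let $m=\min(f,g)$. Both $A_f-m_lm_{l'}$ and $A_g-m_lm_{l'}$ lie between $0$ and $S_lS_{l'}(|u_l|+|u_{l'}|)$. By \eqref{R3},
\[
I_3\le Cw_L\int|u_l|\,m_lm_{l'}\,|\Delta D|+C\lambda^{-13/20}a_Ka_L\,E_L .
\]

We now transfer the finite difference from $D$ to $S$. We use $\Delta D=S_{k'}\Delta u+u_k\Delta S$ if $S_k\ge S_{k'}$, and $\Delta D=S_k\Delta u+u_{k'}\Delta S$ otherwise. In both cases,
\[
|\Delta D|\le(S_k+S_{k'})\,|\Delta u|+2\,\big(h_k^{1/2}+h_{k'}^{1/2}\big)\,\sigma .
\]
Since $m_lm_{l'}\le A$ and $w_L\le w_K$, the first term contributes at most
\[
\eps\,\cE+C_\eps\,w_L\int h_lS_{l'}(S_k+S_{k'})\le\eps\,\cE+C_\eps\,\lambda^{-13/20}a_Ka_L\,E_L .
\]
For the second term we use $|u_l|\,m_l^{1/2}\le h_l^{1/2}$ and H\"older's inequality. For $x\in\{k,k'\}$,
\[
\int h_l^{1/2}h_x^{1/2}\,m_l^{1/2}m_{l'}\,\sigma
\le\Big(\int h_lh_x\Big)^{1/2}\Big(\int m_lm_{l'}\,\sigma^{8/3}\Big)^{3/8}\Big(\int m_lm_{l'}^5\Big)^{1/8}.
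\]
The three integrals are estimated as follows.
\begin{itemize}
\item By Lemma~\ref{block}(i), the first is at most $CK^2L^{11/2}E_KE_L/(w_Kw_L)$.
\item Since $m_lm_{l'}\le\min(A_f,A_g)$, the second is at most $CK^{-13/3}\cD_{KL}$, where $\cD_{KL}=\cD_{KL}(f)+\cD_{KL}(g)$.
\item Since $m_lm_{l'}^5\le S_l^6+S_{l'}^6$, the third is at most $CK^4L^{-21}a_L^6$.
\end{itemize}
The powers of $K$ and $L$ combine to
\[
K^{1-\frac{13}8+\frac12}\,L^{\frac{11}4-\frac{21}8}=\lambda^{-1/8}.
\]
Using $w_L\le(w_Kw_L)^{1/2}$ and $X^{3/8}\le1+X$, we conclude that
\begin{equation}\label{I3}
I_3\le\eps\,\cE+C_\eps\lambda^{-13/20}a_Ka_L\,E_L+C\lambda^{-1/8}\big(1+a_L^2\,\cD_{KL}\big)(E_KE_L)^{1/2}.
\end{equation}

We take $\eps$ small, add \eqref{I1}, \eqref{I2} and \eqref{I3}, and sum over the blocks. This gives
\begin{equation}\label{main}
\frac{d\cH}{dt}\le C\big(1+\|S\|_{1/2}^2+\Theta(t)\big)\,\cH+C\sum_{K\ge\lambda_0L}G_{KL},
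\end{equation}
where $\Theta=\sum_{K\ge L}\lambda^{-1/8}a_L^2\,\cD_{KL}$. By \eqref{apriori}, $\int_0^T\Theta\,dt\le C_s$. Only the terms $G_{KL}$ remain, and this is where the two assumptions differ.

\subsection{Rough spectra}

Since $\sigma^2\le C(S_k+S_{k'})$, the rate \eqref{R3} gives
\begin{equation}\label{crude}
G_{KL}\le C\lambda^{-13/20}a_Ka_L\,\frac{w_K}{w_L}\,E_L .
\end{equation}
For $L\ge1$ the ratio $w_K/w_L$ is bounded, and these terms add up to at most $C\|S\|_0^2\,\cH$. For $L<1$ we have $w_L\ge cL^{11/4}$ and $a_L\le L^{9/4}\|S\|_{9/4}$, so that
\[
G_{KL}\le C\|S\|_{9/4}^2\,L^{3/20}\,w_KK^{-13/20}\,E_L .
\]
As $\sum_Kw_KK^{-13/20}<+\infty$, we get $\sum G_{KL}\le C\|S\|_{9/4}^2\,\cH$. Gronwall's lemma proves the first part of the theorem.

\subsection{Singular spectra}

For $L\ge1$ we keep \eqref{crude}. For $L<1$ we use the regularity of the solutions. Let $\cI=\cI(f)+\cI(g)$. We have
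\[
\sigma^2\le CL^2\int_0^1\big(|\nabla\sqrt f|^2+|\nabla\sqrt g|^2\big)(k_s)\,ds,
\]
and therefore, by Lemma~\ref{block}(i),
\[
\int h_l\,\sigma^2\,d\mu_{KL}\le CL^{15/2}\,w_K^{-1}\,\cI\int_{\cC_L}h .
\]
On the other hand, H\"older's inequality with exponents $6/5$ and $6$, followed by Lemma~\ref{block}(ii) with $r=p/6$, gives
\[
\int h_l\,S_{l'}^5\,(S_k+S_{k'})\,d\mu_{KL}\le C\lambda^{10/p}K^{-3/4}L^{-73/4}\,a_L^5\,a_K\int_{\cC_L}h .
\]
Recall that $10/p\le1/2$ and $a_L\le L^{1/2}\|S\|_{1/2}$. Interpolating between these two bounds, we find
\begin{align*}
G_{KL}&\le w_K\Big(\int h_l\,\sigma^2\,d\mu_{KL}\Big)^{4/5}\Big(\int h_l\,S_{l'}^5\,\sigma^2\,d\mu_{KL}\Big)^{1/5}\\
&\le Cw_K^{1/5}K^{-1/20}\,\frac{L^{9/4}a_L}{w_L}\,a_K^{1/5}\,\cI^{4/5}\,E_L\\
&\le C\|S\|_{1/2}^{6/5}\;w_K^{1/5}K^{-1/20}\,\cI^{4/5}\,E_L .
\end{align*}
The series $\sum_Kw_K^{1/5}K^{-1/20}$ converges. Thus $\sum G_{KL}\le C_s(1+\cI^{4/5})\,\cH$, and \eqref{main} gives the second part of the theorem. \qed

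\section{Proof of the propagation estimates and of the Cauchy theorem}\label{s4}

\subsection{Propagation of the size of the spectrum}

For $\beta\ge1$ and a datum $n_0$, define the envelope
\[
\bar a_N=\sup_{N'}\ \min(N/N',N'/N)^{\beta}\,a_{N'}(n_0).
\]
If $\beta>\theta$, then $\sum_N\max(1,N^{-2\theta})\,\bar a_N^2\le C_{\beta,\theta}\|n_0\|_\theta^2$.

\begin{proposition}\label{size}
Let $n$ be a solution of class {\bf H1} or {\bf H2} on $[0,T]$, of \eqref{eq} or of a truncated equation, with datum $n_0$. Then
\begin{gather}
a_N(n(t))\le C\,\bar a_N\,\exp\Big(C_\beta\int_0^t\|n\|_0^2\,ds\Big),\label{env}\\
\int_0^T\sum_{L\le K}\cD_{KL}(n)\,dt\le C\Big(1+\int_0^T\|n\|_0^2\,dt\Big)\sup_{t\le T}\|n(t)\|_0^{4/3}.\label{diss}
\end{gather}
In particular, \eqref{apriori} holds.
\end{proposition}

\begin{proof}
Let $r\in\{4/3,p\}$ and $a_N=a_N(n(t))$. Fix a smooth function $0\le\zeta^0\le1$, equal to $1$ on $\cC_1$ and supported in $\{1/16\le|k|\le8\}$. Put $\zeta(k)=\zeta^0(k/N)$ and
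\[
y_N=N^{19r/4-2}\int\zeta^2n^r\,dk .
\]
We test the equation against $\varphi=\zeta^2n^{r-1}$; this is justified at the end of the proof. A block contributes through $\varphi_k$ only if $K/N\in[2^{-6},2^6]$, and through $\varphi_l$ only if $L/N\in[2^{-6},2^6]$.

Consider first the term $n_ln_{l'}\Delta n\,\varphi_k$. With $\bar\zeta=\max(\zeta_k,\zeta_{k'})$, we have
\[
\Delta\varphi=\bar\zeta^2\,\Delta(n^{r-1})+O\big(\bar\zeta\,|\Delta\zeta|\,(n_k+n_{k'})^{r-1}\big).
\]
By Young's inequality,
\[
\Delta n\,\Delta\varphi\ge c\,\bar\zeta^2\,(\Delta n)^2(n_k+n_{k'})^{r-2}-C\,(\Delta\zeta)^2(n_k+n_{k'})^r .
\]
Since $|\Delta\zeta|\le C/\lambda$, the factor $(\Delta\zeta)^2$ compensates exactly the growth of the rate \eqref{R1}. By \eqref{ibp},
\begin{multline*}
\int n_ln_{l'}\Delta n\,\varphi_k\,d\mu_{KL}\\
\le-c\int n_ln_{l'}\,\bar\zeta^2(\Delta n)^2(n_k+n_{k'})^{r-2}\,d\mu_{KL}+Ca_L^2\int_{\cC_K}n^r .
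\end{multline*}

The other terms are bounded in absolute value, using \eqref{R2}--\eqref{R4} and $n_{l'}n_l^{r-1}\le n_l^r+n_{l'}^r$. Their sum is at most
\[
C\lambda^{-2}a_Ka_L\int_{\cC_K}n^r\qquad\text{or}\qquad C\big(\lambda^{-13/20}a_Ka_L+\lambda^{-11/2}a_K^2\big)\int_{\cC_L}n^r,
\]
according to whether they involve $\varphi_k$ or $\varphi_l$. We sum over the blocks and keep the dissipation only for $K=N$, where $\bar\zeta=1$. In time-integrated form, we get
\begin{multline}\label{yN}
\frac{dy_N}{dt}+c\,N^{19r/4-2}\sum_{L\le N}\int n_ln_{l'}(\Delta n)^2(n_k+n_{k'})^{r-2}\,d\mu_{NL}\\
\le C\,\|n\|_0^2\,\max_{|i|\le6}a_{2^iN}^r .
\end{multline}

For $r=4/3$ we have $(\Delta n)^2(n_k+n_{k'})^{-2/3}\ge\sigma(n)^{8/3}$ and $y_N\le C\|n\|_0^{4/3}$. This proves \eqref{diss}. For $r=p$ we have $a_N^p\le y_N\le C\max_{|i|\le1}a_{2^iN}^p$. The bounded function $Y_N=\sup_{N'}\min(N/N',N'/N)^{\beta p}\,y_{N'}$ therefore satisfies
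\[
Y_N(t)\le C\,\bar a_N^p\,2^{\beta p}+C_\beta\int_0^t\|n\|_0^2\,Y_N\,ds ,
\]
and Gronwall's lemma gives \eqref{env}, with constants depending on $\beta$.

It remains to justify the choice of $\varphi$. Let $\Phi_R(x)=\int_0^x\min(y,R)^{r-1}dy$, and use first the admissible test function $\zeta^2\Phi_R'(n)$. Let $\eps>0$. For the blocks with $L<\eps$, the convexity of $\Phi_R$, \eqref{ibp} and \eqref{R1} give
\begin{align*}
\int n_ln_{l'}\Delta n\;\zeta_k^2\,\Phi_R'(n_k)\,d\mu_{KL}&\le\int n_ln_{l'}\,\Phi_R(n_k)\,\Delta(\zeta^2)\,d\mu_{KL}\\
&\le C_N\,L^{-1}a_L^2\int_{\cC_K}n^r .
\end{align*}
All the other terms converge as $R\to\infty$, by dominated convergence, and are estimated as above. We then let $\eps\to0$, noting that $\int_0^T\sum_{L<\eps}L^{-1}a_L^2\,dt\to0$.
\end{proof}

\subsection{Rough spectra}

We prove the first part of Theorem~\ref{cauchy}. Uniqueness follows from Theorem~\ref{stab}.

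\smallskip\noindent{\em The truncated equations.}
The operator $Q^j$ only involves a compact annulus, outside of which the spectrum does not evolve. On this annulus it is a bounded trilinear map on $L^p$. Indeed, consider a term $n_xn_yn_z$ tested against $\varphi_o$. If $o\in\{x,y,z\}$, the bound follows directly from \eqref{R1}--\eqref{R4}. Otherwise it follows from these rates and from the inequality
\[
\int|\varphi_o\,n_xn_yn_z|\le\Big(\int|\varphi_o|^{p'}|n_yn_z|\Big)^{1/p'}\Big(\int|n_x|^p\,|n_yn_z|\Big)^{1/p}.
\]
Moreover $Q^j(n)$ is the sum of a term which is nonnegative when $n\ge0$, and of $n$ times a bounded function. The Cauchy--Lipschitz theorem thus gives a nonnegative local solution $n^j$ with datum $n_0$.

By \eqref{env} with $\beta=3$ and a continuity argument, $n^j$ exists on $[0,T]$ with $T=c\|n_0\|_0^{-2}$, and on this interval
\begin{equation}\label{unif}
a_N(n^j(t))\le C\,\bar a_N .
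\end{equation}

\smallskip\noindent{\em Passage to the limit.}
By \eqref{tail1} and \eqref{unif}, there is a sequence $\eps_j\to0$ such that, for all $i>j$ and $t\le T$,
\[
\|(Q^i-Q^j)(n^i(t))\|_{L^1_w}\le\eps_j .
\]
We apply the computation of Section~\ref{s3} to $f=n^j$ and $g=n^i$, on the blocks of $Q^j$. The remaining blocks add at most $3\eps_j$ to $d\cH/dt$, because $|2u+u^2|\le3$. Hence $\cH(n^j(t),n^i(t))\le C_s\,\eps_j$.

By \eqref{hell2}, $n^j$ converges in $C([0,T];L^1_w)$ to some $n\ge0$, which satisfies \eqref{unif} by Fatou's lemma. The rates \eqref{R1}--\eqref{R4} show that $Q_{KL}(n^j)\to Q_{KL}(n)$ in $L^1_w$ for each block. The series over the blocks is dominated, by \eqref{tail1} and \eqref{unif}. Thus $n$ is a solution of class {\bf H1} on $[0,T]$. Restarting the construction at any time gives the maximal solution and \eqref{life}.

\smallskip\noindent{\em Conservation laws.}
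Each truncated equation conserves action, energy and momentum, because $J$ is odd under the exchange. Suppose that $\|n_0\|_\theta<+\infty$ with $\theta>11/4$. Then \eqref{env} with $\beta>\theta$ bounds $\int_{\cC_N}(1+|k|)\,n^j$ by a multiple of $(1+N)N^{-11/4}\bar a_N$, which is summable. The conservation laws therefore pass to the limit.

\smallskip\noindent{\em The Fisher information.}
Let $\cJ(n)=\cI(n)+\|n\|_{L^1_w}$. The symmetries \eqref{sym} act on $\sqrt n$ with the generators $k^\perp\cdot\nabla$ and $k\cdot\nabla+19/8$. By \eqref{hell} and the characterization of $H^1$ by difference quotients,
\begin{gather}
\cH(n,n^z)\le C\,|z-1|^2\,\cJ(n)\qquad\text{for }|z-1|\le1/2,\label{F1}\\
\cJ(n)\le C\|n\|_{L^1_w}+C\limsup_{z\to1}\frac{\cH(n,n^z)}{|z-1|^2}.\label{F2}
\end{gather}
For $|z-1|\le1/2$, the function $n^z$ is a solution whose norms are comparable to those of $n$. We apply the first part of Theorem~\ref{stab} to the pair $(n,n^z)$, and use \eqref{F1} at time $0$ and \eqref{F2} at time $t$. It follows that $\cI(n(t))$ is locally bounded on $[0,T^*)$ if $\cI(n_0)<+\infty$.

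\subsection{Singular spectra}

We turn to the second part of Theorem~\ref{cauchy}. Uniqueness again follows from Theorem~\ref{stab}. In this subsection, $C_0$ denotes constants which depend only on $p$, $\|n_0\|_{1/2}$ and $\cI(n_0)$.

Truncating the kernel would destroy the symmetries \eqref{sym}, so we truncate the datum instead. Let $0\le\chi\le1$ be smooth, equal to $0$ for $|k|\le1$ and to $1$ for $|k|\ge2$. Put $n_0^\eps=\chi(k/\eps)^2\,n_0$. These data satisfy {\bf H1}, they converge to $n_0$ in $L^1_w$, and $\cJ(n_0^\eps)\le C_0$.

By the previous subsection, the corresponding solutions $n^\eps$ exist on a common interval $[0,T_0]$, where $T_0>0$ depends only on $p$ and $\|n_0\|_{1/2}$. They satisfy \eqref{unif} with the envelope of $n_0$, so that $\|n^\eps(t)\|_{1/2}\le C_0$. For each $\eps$, the function $\cJ(n^\eps(t))$ is bounded on $[0,T_0]$. In particular, $n^\eps$ is of class {\bf H2}.

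We may therefore apply the second part of Theorem~\ref{stab} to the pair $(n^\eps,(n^\eps)^z)$. With \eqref{F1} and \eqref{F2}, this gives
\[
\cJ(n^\eps(t))\le C_0\exp\Big(C_0\int_0^t\cJ(n^\eps(s))^{4/5}\,ds\Big).
\]
By a continuity argument, $\cJ(n^\eps(t))\le2C_0$ on an interval $[0,T]$ whose length depends only on $T_0$ and $C_0$.

The second part of Theorem~\ref{stab} now shows that $n^\eps$ is a Cauchy family in $C([0,T];L^1_w)$. By lower semicontinuity, its limit $n$ satisfies the bounds in {\bf H2}. As before, $Q_{KL}(n^\eps)\to Q_{KL}(n)$ for each block. The series is dominated by \eqref{tail1} for $\lambda<\lambda_0$ and by \eqref{tail2} for $\lambda\ge\lambda_0$, together with \eqref{unif}. Hence $n$ is a solution of class {\bf H2}, and the proof of Theorem~\ref{cauchy} is complete. \qed

\medskip\noindent{\bf Remark.}
The two exponents in our assumptions play different roles. The exponent $17/4$ at the origin corresponds to $\nu<1$, which is also the range of the Cauchy theory in \cite{DM}. It appears here because we expand finite differences only to first order, and it may well be technical. The exponent $19/4$ at infinity is imposed by \eqref{sym}: for slower decay, the time scale of the interactions between comparable short waves tends to zero as $|k|\to\infty$. Our results are local in time, and they do not cover a Kolmogorov--Zakharov tail $|k|^{-4}$ extending to infinity. Such a tail is expected to form in finite time through the direct cascade. By \eqref{life}, it cannot appear before $\|n(t)\|_0$ blows up. We do not know how to prove that this blow-up occurs.

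\end{document}
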